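# Inverse Resonance Scattering by Convex Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex polygon traps no reflected rays, but diffracted waves travel back and forth along its sides and generate scattering resonances. This paper studies the recovery of the polygon from these resonances, or from the scattering phase, for the Dirichlet or Neumann condition. We prove that a convex polygon with pairwise distinct side lengths, or with pairwise distinct angles, is determined up to congruence among all convex polygons. So are all triangles, parallelograms and regular polygons. Without any restriction on the shape, we prove that only finitely many convex polygons share the same resonances. The proofs use an exact formula for the wave trace and the analytic continuation of its singular terms, which separates diffractive orbits of equal length.

## 1. Introduction

### 1.1. Overview

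The exterior form of Kac's question asks whether an obstacle is determined by its resonances or by its scattering phase. Hassell and Zelditch [10] proved in 1999 that smooth planar obstacles with a common scattering phase form a compact set. Zelditch [19] later proved uniqueness within a class of analytic obstacles with two mirror-symmetric components, using the ray trapped between them.

A convex polygon has no such ray. Its closed orbits run along the boundary and are diffracted at each vertex they meet. We recover the obstacle from these orbits.

Let $P\subset\mathbb R^2$ be a compact convex $n$-gon with perimeter $|\partial P|$, and let $\Omega=\mathbb R^2\setminus P$. The *angle* at a vertex will always mean the turning angle $\alpha\in(0,\pi)$, so the angles sum to $2\pi$. Let $\Delta_\Omega\ge0$ be the Neumann ($\varepsilon=1$) or Dirichlet ($\varepsilon=-1$) Laplacian. The boundary condition is fixed throughout. The relative wave trace is the distribution
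$$w_P(t)=\operatorname{Tr}\big(\cos t\sqrt{\Delta_\Omega}-1_\Omega\cos t\sqrt{\Delta_{\mathbb R^2}}\,1_\Omega\big).$$

**Definition 1.** For convex polygons $P,Q$, we write $P\sim Q$ if $w_P-w_Q\in C^\infty(0,\infty)$.

Zworski's Poisson formula for black box operators [20, Theorem 1] expresses $w_P$ on $t>0$, up to a smooth function, as a sum of exponentials over the resonances in a conic neighbourhood of the real axis. Hence $P\sim Q$ if these resonances agree with multiplicity, even with finitely many exceptions. By the Birman–Krein formula, $P\sim Q$ also holds if the scattering phases agree. See [19, §3] for both formulas.

### 1.2. Uniqueness

**Definition 2.** A *flag* of $P$ is a side together with one of its endpoints. Its *label* is the pair $(l,\alpha)$ formed by the length of the side and the angle at that endpoint. We consider two conditions on $P$.

- **(A)** For each label, the flags with that label lie all on one side or all at one vertex.
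- **(B)** Any two flags with the same label are related by a symmetry of $P$.

**Theorem 1.** *Let $P$ be a convex polygon satisfying* (A) *or* (B)*. Every convex polygon $Q$ with $Q\sim P$ is congruent to $P$.*

**Remark 1.** Condition (A) holds if the side lengths are pairwise distinct, and also if the angles are pairwise distinct. In particular it holds on an open dense set of convex $n$-gons. Condition (B) holds for isosceles triangles, parallelograms and regular polygons. Neither condition is imposed on $Q$, and its number of sides is not assumed known.

### 1.3. Finiteness

**Theorem 2.** *For every convex polygon $P$, there are only finitely many congruence classes of convex polygons $Q$ with $Q\sim P$.*

Thus every isopolar or isophasal set of convex polygons is finite modulo congruence. Every continuous isopolar deformation through convex polygons is trivial.

**Remark 2.** We do not prove uniqueness for all convex polygons. A polygon not covered by Theorem 1 has both a repeated side length and a repeated angle. For such polygons we obtain only Theorem 2.

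### 1.4. Discussion

For earlier results on exterior inverse spectral problems we refer to the survey [5]. Besides [10, 19], they include the resonant rigidity of balls in odd dimensions [11, 4]. For polygons, Baskin and Wunsch [2] found a logarithmic resonance-free region. Hillairet and Wunsch [14] showed, under geometric hypotheses, that the first string of resonances is governed by the longest geodesic between vertices. We know of no earlier theorem that recovers a polygonal obstacle from its resonances.

In the interior problem, uniqueness fails for non-convex polygons [8]. Wave trace singularities have been used to determine triangles [6] and trapezoids [12].

The leading singularity of a diffractive closed orbit was computed in [13, 7]. It is not enough for our purpose. Even when the sides are distinct, one side may be as long as several others together. Different orbits then arrive at the same time, and their leading terms cannot be told apart.

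We therefore use the whole contribution of each orbit. Exact multiple diffraction series are due to Šťovíček [18] and to Hannay and Thain [9], and wedge scattering in the basis used below appears in [16]. We prove the version we need. Each contribution is analytic after its arrival time, and its continuation has new singularities created by the poles of the diffraction coefficient. Bao, Chen, Lu and Xiong [1] used these poles to identify a corner from near-field measurements, and we use them in the same way to distinguish individual wedges. The main work here is to separate sums of doubly and quadruply diffracted waves, which are observed only through one function of time.

### Structure of the paper

Section 2 derives the trace formula. Section 3 separates the orbits that cover one or two sides (Theorems 3 and 4). Theorem 1 is proved in Section 4 and Theorem 2 in Section 5.

## 2. The Green function and the wave trace outside a polygon

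### 2.1. The Green function of a wedge

For $\kappa>0$, let $G_D$ be the Green function of $\Delta_D+\kappa^2$ on a domain $D$, and let $G_0=G_{\mathbb R^2}$. Let $W$ be the wedge of opening $\beta=\pi+\alpha$. The method of images replaces $W$ by the cone of angle $2\beta$, as in [3]. The Kontorovich–Lebedev transform in the radial variable then gives the classical formula
$$G_W=\frac1{\pi^2}\int_0^\infty K_{ip}(\kappa r)K_{ip}(\kappa r')\frac{\sinh\pi p}{\sinh\beta p}\Big[\cosh p(\beta-|\theta-\theta'|)+\varepsilon\cosh p(\beta-\theta-\theta')\Big]dp. \tag{2.1}$$

Over each face, $W$ contains a quadrant $\{x>0,\ y>0\}$, where $x$ is measured along the face from the tip. Let $\mathfrak h$ be the space of real functions in $L^2(\mathbb R,ds)$ of parity $\varepsilon$, and let $A$ be multiplication by $\kappa\cosh s$. Put
$$\phi(y)=(2\pi)^{-1/2}\cos(\kappa y\sinh s),\qquad \psi(x,y)=e^{-xA}\phi(y)\in\mathfrak h,$$
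with $\sin$ in place of $\cos$ when $\varepsilon=-1$. The half-plane $H=\{y>0\}$ has Green function
$$G_H=\int_{\mathbb R} e^{-|x-x'|A}\phi(y)\phi(y')\,ds.$$
Let $R_\alpha$ and $T_\alpha$ be the Fourier multipliers on $\mathfrak h$ with symbols
$$\widehat R_\alpha(p)=\frac{\sinh\alpha p}{\sinh\beta p},\qquad \widehat T_\alpha(p)=\frac{\sinh\pi p}{\sinh\beta p}.$$

**Lemma 1.** *If $\mathbf x,\mathbf x'$ lie in the same quadrant, then*
$$G_W=G_H-\varepsilon\langle\psi(\mathbf x),R_\alpha\psi(\mathbf x')\rangle.$$
*If they lie in different quadrants, then $G_W=\langle\psi(\mathbf x),T_\alpha\psi(\mathbf x')\rangle$.*

*Proof.* In polar coordinates on a quadrant, the unitary Fourier transform of $\psi(\mathbf x)$ is $\pi^{-1}K_{ip}(\kappa r)\cosh p\theta$ if $\varepsilon=1$. It is $-i\pi^{-1}K_{ip}(\kappa r)\sinh p\theta$ if $\varepsilon=-1$.

For the first formula, subtract from (2.1) its value at $\beta=\pi$ and use
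$$\sinh\pi p\,\cosh p(\beta-\theta)-\sinh\beta p\,\cosh p(\pi-\theta)=-\sinh\alpha p\,\cosh p\theta .$$
For the second, replace $\theta'$ by $\beta-\theta'$ in (2.1). Plancherel's theorem gives both claims. ∎

With $\lambda=\pi/\beta$, the convolution kernels are
$$R_\alpha(s)=\frac{\sin\pi\lambda}{2\beta(\cosh\lambda s-\cos\pi\lambda)},\qquad T_\alpha(s)=\frac{\sin\pi\lambda}{2\beta(\cosh\lambda s+\cos\pi\lambda)}.$$
Write $\rho_\alpha(u)=R_\alpha(iu)$ and $\tau_\alpha(u)=T_\alpha(iu)$. These functions are even. Their poles are simple and lie at $\pm\pi+2\beta\mathbb Z$ and $\pm\alpha+2\beta\mathbb Z$ respectively. At the first positive poles,
$$\rho_\alpha(u)\sim\frac1{2\pi(\pi-u)},\qquad \tau_\alpha(u)\sim\frac1{2\pi(\alpha-u)}. \tag{2.2}$$
The only pole of $\rho_\alpha$ in $(\pi,3\pi)$ is $\pi+2\alpha$. Consequently,
$$\text{the functions }1\text{ and }\rho_\alpha\ (0<\alpha<\pi)\text{ are linearly independent.} \tag{2.3}$$

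### 2.2. The determinant formula

Let $\mathcal H$ be the direct sum of one copy of $\mathfrak h$ for each flag of $P$. We define two operators on $\mathcal H$.

- $S$ acts on the two flags at a vertex of angle $\alpha$ by $\begin{pmatrix}-\varepsilon R_\alpha&T_\alpha\\ T_\alpha&-\varepsilon R_\alpha\end{pmatrix}$.
- $E$ exchanges the two flags $\nu,\bar\nu$ on a side of length $l$ and multiplies by $e^{-lA}$.

Since $\widehat R_\alpha+\widehat T_\alpha\le1$, we have $\|S\|\le1$, while $\|E\|<1$. The kernel of $ES$ is a Schwartz function, so
$$F(\kappa):=\log\det(1-ES)=-\sum_{k\ge1}\frac1k\operatorname{Tr}(ES)^k$$
is well defined.

**Proposition 1.** *There are constants $c_1,c_2$ such that*
$$\int_\Omega(G_\Omega-G_0)(\mathbf x,\mathbf x)\,d\mathbf x=\frac{c_1}\kappa+\frac{c_2}{\kappa^2}+\frac{F'(\kappa)}{2\kappa}.$$

*Proof.* By convexity, $\Omega$ is tiled by half-strips $\Sigma_e=\{0<x<l_e,\ y>0\}$ over the sides and by sectors at the vertices. Let $H_e$ be the half-plane over the side $e$, and let $W_v$ be the exterior wedge at the vertex $v$.

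*Step 1) The Green function in a strip.* For $\mathbf x\in\Sigma_e$, let $\Psi(\mathbf x)\in\mathcal H$ have components $\psi(x,y)$ and $\psi(l_e-x,y)$ at the two flags of $e$, and zero elsewhere. We claim that on $\Sigma_e\times\Sigma_e$,
$$G_\Omega-G_{H_e}=\langle\Psi(\mathbf x),B\Psi(\mathbf x')\rangle,\qquad B=(1-SE)^{-1}S. \tag{2.4}$$

Fix $\mathbf x'\in\Sigma_e$ and put $\xi=B\Psi(\mathbf x')$, so that $\xi=S(\Psi(\mathbf x')+E\xi)$. For each flag $\nu$ at $v$, write
$$\xi_{\bar\nu}=\int_0^\infty\phi(y)\mu_\nu(y)\,dy.$$
The extension of $\mu_\nu$ with parity $\varepsilon$ lies in $H^{-1/2}(\mathbb R)$. Place this density on the ray $x=l$ in the corresponding quadrant of $W_v$, where $l$ is the length of the side. Its single layer potential for $G_{W_v}$ has finite energy. Let $u_v$ be the sum of the two potentials, plus $G_{W_v}(\cdot,\mathbf x')$ if $v$ is an endpoint of $e$.

By Lemma 1 and the equation for $\xi$, the function $u_v$ equals $\langle\Psi(\mathbf x),\xi\rangle$ on each strip adjacent to $v$, with $G_{H_e}(\mathbf x,\mathbf x')$ added on $\Sigma_e$. Restrict $u_v$ to these two strips and the sector between them. The restrictions agree on overlaps. They define a solution of $(\Delta+\kappa^2)u=\delta_{\mathbf x'}$ on $\Omega$ that satisfies the boundary condition and has finite energy away from $\mathbf x'$. This solution is $G_\Omega(\cdot,\mathbf x')$, which proves (2.4).

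*Step 2) Subtracting the local terms.* Let $\Gamma_e$ be the outward normal ray from the midpoint of $e$. These rays cut $\Omega$ into pieces $\Omega_v$. The wedge $W_v$ is the union of $\Omega_v$ and two quadrants $Z_{v,e}=\{x>l_e/2,\ y>0\}$. Integrating kernels on the diagonal, put
$$J=\sum_v\Big(\int_{\Omega_v}(G_\Omega-G_{W_v})-\sum_{e\ni v}\int_{Z_{v,e}}(G_{W_v}-G_{H_e})\Big).$$
The difference $\int_\Omega(G_\Omega-G_0)-J$ is a sum of three kinds of integrals:

- $G_{H_e}-G_0$ over the strips;
- $G_{W_v}-G_0$ over the sectors;
- $G_{W_v}-G_{H_e}$ over the full quadrants at $v$.

By scaling, it equals $c_1/\kappa+c_2/\kappa^2$.

*Step 3) A Rellich identity.* Let $g$ be a symmetric kernel solving the homogeneous equation in each variable. On the diagonal, put
$$\Theta[g]_{ij}=\partial_i\partial_j'g-\tfrac12\delta_{ij}(\nabla\cdot\nabla'+\kappa^2)g .$$
Then $\operatorname{div}\big(\Theta[g](\mathbf x-v)\big)=-\kappa^2g$.

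Apply this to each integral in $J$. The flux through the faces at $v$ vanishes by the boundary condition. There is no flux at infinity, by exponential decay. There is none at $v$, since separation of variables gives $\Theta=O(r^{2\lambda-2})$ there. Adding the contributions of the two endpoints of each side leaves
$$-\kappa^2J=\sum_el_e\int_{\Gamma_e}\Theta[G_\Omega-G_{H_e}]_{xx}\,dy,\qquad \Theta[g]_{xx}=\tfrac12(\partial_x\partial_{x'}-\partial_y\partial_{y'}-\kappa^2)g.$$

By Fourier inversion, as operators on $\mathfrak h$,
$$\int_0^\infty\phi\otimes\phi\,dy=(2A)^{-1},\qquad\int_0^\infty(\partial_y\phi\otimes\partial_y\phi+\kappa^2\phi\otimes\phi)\,dy=A/2.$$
Insert (2.4). The blocks $B_{\nu\nu}$ contribute zero, and each block $B_{\bar\nu\nu}$ contributes $-\frac12\operatorname{Tr}(Ae^{-l_eA}B_{\bar\nu\nu})$ to the integral over $\Gamma_e$. Since $S$ is independent of $\kappa$ and $\kappa\partial_\kappa e^{-lA}=-lAe^{-lA}$, we obtain
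$$-\kappa^2J=\tfrac12\operatorname{Tr}\big((\kappa\partial_\kappa E)B\big)=-\tfrac12\kappa F'(\kappa).\qquad∎$$

### 2.3. The wave trace

Expanding $\operatorname{Tr}(ES)^k$ gives a sum over closed walks $\gamma$ of $k$ steps along the sides, with a marked first step. Let $l_j$ be the length of the $j$th step and let $L=\sum l_j$. At the end of that step, put $D_j=T_\alpha$ if the walk continues and $D_j=R_\alpha$ if it turns back. The number of turns is even, so the factors $-\varepsilon$ cancel.

The term of $\gamma$ is $\int e^{-\kappa t}f_\gamma(t)\,dt$, where
$$f_\gamma(t)=\frac12\int_{\mathbb R^k}\delta\Big(t-\sum_j l_j\cosh s_j\Big)\prod_{j<k}D_j(s_j-s_{j+1})\,\big[D_k(s_k-s_1)+\varepsilon D_k(s_k+s_1)\big]\,ds. \tag{2.5}$$
This function vanishes for $t<L$. The substitution $y_j=\sqrt{2l_j}\sinh(s_j/2)$ turns it into a spherical mean. Hence $f_\gamma$ is real analytic for $t>L$, and
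$$f_\gamma(L+\sigma)=\sigma^{k/2-1}h(\sigma),\qquad h\text{ analytic at }0. \tag{2.6}$$

**Proposition 2.** *For $t>0$ we have the locally finite expansion*
$$w_P(t)=\frac t2\sum_\gamma\frac{f_\gamma(t)}{k(\gamma)}.$$

*Proof.* Pairing $w_P$ with $(4\pi\eta)^{-1/2}e^{-t^2/4\eta}$ gives the relative heat trace at time $\eta$. Its Laplace transform at $\kappa^2$ is the integral in Proposition 1. The same two operations applied to
$$2c_1\delta(t)+c_2+\frac{|t|}2\sum_\gamma \frac{f_\gamma(|t|)}{k(\gamma)}$$
amount to pairing with $e^{-\kappa|t|}/2\kappa$. They give the right side of Proposition 1. Both operations are injective on the even distributions and functions involved. ∎

By (2.6), a finite linear combination of terms $f_\gamma$ with a common length $L$ is smooth at $L$ only if it vanishes identically. Therefore
$$P\sim Q\ \Longrightarrow\ \sum_{\gamma\text{ of length }L}\frac{f_\gamma}{k(\gamma)}\ \text{ is the same for }P\text{ and }Q,\text{ for every }L. \tag{2.7}$$

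## 3. The diffracted waves along one and two sides

An *arc* is a sequence $X=(\alpha_0,l_1,\alpha_1,\dots,l_k,\alpha_k)$ of angles and lengths. Its length is $|X|=\sum l_j$. Let $f_X$ be the function (2.5) for the walk that runs once along $X$ and back. It is unchanged when $X$ is reversed. In this section, coefficients $c_X$ are real, finitely supported and invariant under reversal.

### 3.1. One side

**Theorem 3.** *If $\sum_{a,b}c_{ab}f_{(a,l,b)}=0$, then every $c_{ab}$ vanishes.*

*Proof.* In (2.5), put $t=2le^r$ and $\cosh\frac{s_1\mp s_2}2=e^{r_\mp}$. The constraint becomes $r=r_-+r_+$. With $e^r=\cos(u/2)$, define
$$h_0(r)=(1-e^{-2r})^{-1/2},\qquad h_a=\rho_a(u)h_0,\qquad h_{ab}=\rho_a(u)\rho_b(u)h_0 .$$
The hypothesis becomes
$$\sum_{a,b}c_{ab}\,(h_{ab}*h_0+\varepsilon\,h_a*h_b)=0,\qquad (h*\tilde h)(r)=\int_0^rh(z)\tilde h(r-z)\,dz. \tag{3.1}$$

Each of these functions is $r^{-1/2}$ times a holomorphic function on the strip $|\operatorname{Im}r|<\pi$, since there $|\operatorname{Re}u|<\pi$. Moreover, $u\mapsto\log\cos(u/2)$ maps the lower half-plane conformally onto
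$$\mathcal U=\mathbb C\setminus\big(i\pi\mathbb Z+(-\infty,0]\big).$$
The intervals $(\pi,2\pi)$ and $(2\pi,3\pi)$ correspond to the lower and upper edges of the slit at height $\pi$. Since $h_0=\pm i\cot(u/2)$, all the functions are holomorphic in $\mathcal U$ and meromorphic across these edges.

Fix $a\ne\pi/2$. Let $r_a=i\pi+\log\sin a$ be the edge point corresponding to $u=\pi+2a$. At this point:

- $h_a$ has a simple pole;
- $h_{aa}$ has a double pole;
- $h_{ab}$ has at most a simple pole for $b\ne a$;
- all the other functions are regular.

We continue the convolutions to $r_a$ by writing
$$(h*\tilde h)(r)=\int_{i\pi/2}^rh(z)\tilde h(r-z)\,dz+\int_{r-i\pi/2}^r\tilde h(z)h(r-z)\,dz .$$
Let $r$ move in $\mathcal U\cap\{|\operatorname{Im}r-\pi|<\pi/4\}$. Drag both paths as simple arcs in $\mathcal U\cap\{\pi/4<\operatorname{Im}z<5\pi/4\}$. Then $|\operatorname{Im}(r-z)|<\pi$ throughout. Thus only the final segments of the paths, starting at a fixed $z_0\in\mathcal U$ near $r_a$, can produce a singularity at $r_a$.

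On such a segment,
$$\int_{z_0}^r\frac{\tilde h(r-z)}{z-r_a}\,dz=\pm\pi i\,\tilde h(r-r_a)+(\text{holomorphic at }r_a). \tag{3.2}$$
To see this, write $\tilde h(z)=z^{-1/2}b(z)$. The quotient $\big(b(r-z)-b(r-r_a)\big)/(z-r_a)$ is holomorphic in $(r,z)$ and contributes a holomorphic function of $r$. The remaining integral is elementary. A factor regular at $r_a$ likewise contributes a holomorphic function. Differentiating (3.2) in $r_a$ shows that a double pole produces a nonzero multiple of $(r-r_a)^{-3/2}$.

In (3.1), only $h_{aa}*h_0$ has a singularity of that order, so $c_{aa}=0$. By (3.2), the remaining singular terms give
$$\sum_{b\ne a}c_{ab}\big(\rho_b(\pi+2a)\,h_0\pm h_b\big)=0 .$$
Now (2.3) yields $c_{ab}=0$ for every $b$.

Only the term $a=b=\pi/2$ is left. The Laplace transform of $f_{(a,l,a)}$ is $\operatorname{Tr}(e^{-lA/2}R_ae^{-lA/2})^2>0$, so its coefficient vanishes too. ∎

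### 3.2. Two sides

The *triangle* of an arc $(a,l_1,\alpha,l_2,b)$ is the triple $(l_1,\alpha,l_2)$, taken up to reversal.

**Theorem 4.** *Suppose $\sum c_Xf_X=0$, where the arcs have one or two sides and a common length $\ell$. Suppose also that $c_X\neq0$ for some two-sided arc. Then there are two-sided arcs $X,X'$ with the same triangle such that $c_X>0>c_{X'}$.*

We first describe the first singularity met when an integral such as (2.5) is continued to $t<L$. For $m=(m_1,\dots,m_k)\in(0,\infty)^k$ and $g$ analytic near $0$, define for small $\sigma>0$
$$q_m(u)=\sum_jm_j(1-\cos u_j),\qquad\Phi[m;g](\sigma)=\int_{(-\pi,\pi)^k}\delta(\sigma-q_m(u))\,g(u)\,du .$$
Suppose $g$ is the amplitude in (2.5) evaluated at $s=iu$. The substitution $y_j=\sqrt{2m_j}\sin(u_j/2)$ then gives $\Phi[l;g](\sigma)=\sigma^{k/2-1}h(-\sigma)$, with $h$ as in (2.6).

Consider a hyperplane $\Pi=\{\pm u_i\pm u_j=\varphi\}$, with $i\ne j$ and $\varphi>0$. If $\varphi\ge\pi$, it misses $\{q_m<2\min_j m_j\}$, because on it $\cos u_i+\cos u_j\le0$.

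If $\varphi<\pi$, then $q_m$ has a unique minimum on $\Pi$, at a point $p_\Pi$. The minimum value is
$$\omega_\Pi=m_i+m_j-|m_i+m_je^{i\varphi}|,$$
which increases with $\varphi$. Use $u_i$ and the $k-2$ variables other than $u_i,u_j$ as coordinates on $\Pi$, centred at $p_\Pi$. Then $q_m=\omega_\Pi+q_{m_\Pi}$, where $m_\Pi$ is obtained by replacing $m_i,m_j$ with the single entry $|m_i+m_je^{i\varphi}|$.

**Lemma 2.** *Let $g$ be meromorphic, with poles on a locally finite family of such hyperplanes. Let $\omega=\min\omega_\Pi$ and assume $\omega<2\min_j m_j$. Assume also that whenever $\omega_\Pi=\omega$, the pole along $\Pi$ is simple and $p_\Pi$ lies on no other polar hyperplane.*

*Then $\Phi[m;g]$ continues analytically along $(0,\omega)$, and past $\omega$ through either half-plane. The two continuations differ, just to the right of $\omega$, by*
$$2\pi i\sum_{\omega_\Pi=\omega}\Phi[m_\Pi;g_\Pi](\sigma-\omega),\qquad g_\Pi=\big(\varphi-(\pm u_i\pm u_j)\big)g\,\big|_\Pi .$$

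This is an elementary case of the discontinuity formula for a simple pinch [17]. We prove it after Theorem 4.

*Proof of Theorem 4.* Discard the arcs with $c_X=0$. Orient each two-sided arc $X=(a,l_1,\alpha,l_2,b)$ so that $l_1\le l_2$. Its triangle has third side $d=|l_1+l_2e^{i\alpha}|$. Let $\psi_1\ge\psi_2$ be the interior angles opposite $l_2$ and $l_1$ respectively, so that $\psi_1+\psi_2=\alpha$.

Write $\rho^\varepsilon_a(u,v)=\rho_a(u-v)+\varepsilon\rho_a(u+v)$. Up to a common nonzero factor, $f_X$ corresponds to $\Phi[(l_1,l_2,l_1,l_2);g_X]$, where
$$g_X=\tau_\alpha(u_1-u_2)\,\tau_\alpha(v_1-v_2)\,\rho^\varepsilon_a(u_1,v_1)\,\rho^\varepsilon_b(u_2,v_2).$$
We apply Lemma 2 three times. Each time, only the arcs with the smallest $\omega$ contribute to the jump, and they satisfy a new linear relation. By (2.2), the residues introduce no factor depending on $a$ or $b$.

*Step 1) The first singularity.* The nearest hyperplanes are $u_1-u_2=\pm\alpha$ and $v_1-v_2=\pm\alpha$, with $\omega=\ell-d<2l_1$. They are permuted by the symmetries of $g_X$. On the first, $p_\Pi$ is given by $u=(\psi_1,-\psi_2)$, $v=0$, and it lies on no other polar hyperplane. The one-sided arcs do not contribute, since their integrals are analytic on $(0,2\ell)$.

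Keeping the arcs with largest $d$, we obtain
$$\sum c_X\,\Phi\big[(d,l_1,l_2);\ \tau_\alpha(v_1-v_2)\,\rho_a^\varepsilon(x+\psi_1,v_1)\,\rho_b^\varepsilon(x-\psi_2,v_2)\big]=0 .$$

*Step 2) The second singularity.* The nearest poles of the three factors lie on
$$v_1-v_2=\pm\alpha,\qquad x\pm v_1=\pi-\psi_1,\qquad -x\pm v_2=\pi-\psi_2 .$$
By the law of cosines, their values $\omega_\Pi$ are $\ell+d-2d$, $\ell+d-2l_2$ and $\ell+d-2l_1$. The smallest is $\ell+d-2M$, where $M=\max(d,l_2)$. It is at most $d+l_1-l_2$, which is less than $2\min(d,l_1)$ by the triangle inequality.

We keep the arcs with largest $M$. The two signs in each pair contribute equally, by the symmetry $v\mapsto-v$.

*Case 1: $d\ge l_2$.* Here $\psi_1<\pi/2$. The first pair contributes $\Phi[(d,d);g]$, where
$$g=\rho_a^\varepsilon(x+\psi_1,y+\psi_1)\,\rho_b^\varepsilon(x-\psi_2,y-\psi_2). \tag{3.3}$$
At $p_\Pi$ the arguments of $\rho_a,\rho_b$ are $0$, $2\psi_1$ and $-2\psi_2$. None of these is a pole.

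*Case 2: $l_2\ge d$.* Here $\pi-\alpha<\pi/2$. On $x+v_1=\pi-\psi_1$, put $x=\psi_2+y$ and $v_1=\pi-\alpha-y$. The second pair contributes $\Phi[(l_2,l_2);g]$, where
$$g=\varepsilon\,\tau_\alpha(\pi-\alpha-y-v_2)\,\rho_b^\varepsilon(y,v_2). \tag{3.4}$$
At $p_\Pi$ the argument of $\tau_\alpha$ is $\pi-\alpha<\alpha$. The other arguments of $\rho_a,\rho_b$ are $2\alpha-\pi$ and $0$. Again none is a pole.

If $d=l_2$, both contributions occur. If $l_1=l_2\ge d$, the third pair also contributes (3.4), with $a$ in place of $b$.

*Step 3) The third singularity.* The nearest pole of (3.3) lies on $x+y=\pi-2\psi_1$. If $l_1=l_2$, there is also the symmetric pole of $\rho_b$. The nearest pole of (3.4) lies on $-y-v_2=2\alpha-\pi$. In all cases the merged entry is
$$2d\sin\psi_1=2l_2\sin\alpha,$$
so $\omega=2M-2l_2\sin\alpha<2M$. Both (3.3) and (3.4) leave a positive multiple of
$$\varepsilon\rho_b(2z)+\rho_b(\pi-2\alpha), \tag{3.5}$$
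which is regular at $z=0$. If $l_1=l_2$, the same expression with $a$ in place of $b$ is added.

Keep the arcs with largest $l_2\sin\alpha$. They share $\ell$, $d$, $M$ and $d\sin\psi_1$, and these numbers determine the triangle. Indeed, if $M>d$, then $l_2=M$ and $l_1=\ell-M$. If $M=d$, then $\psi_1$ is acute and hence determined. A triangle is fixed by its base, one base angle and the sum of the other two sides.

The multiple of (3.5) depends only on the triangle, so it is the same for all remaining arcs. In one variable, $\Phi[m;g]=0$ forces the even part of $g$ to vanish, and (3.5) is even. Thus the corresponding linear combination of the functions (3.5) is identically zero. Taking the residue at $z=\pi/2$ gives $\sum c_X=0$ over the remaining arcs. This set is nonempty and its coefficients are nonzero, so both signs occur. ∎

*Proof of Lemma 2.* In the variables $y_j=\sqrt{2m_j}\sin(u_j/2)$,
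$$\Phi[m;g](\sigma)=\tfrac12\sigma^{k/2-1}\int_{\mathbb S^{k-1}}\tilde g(\sqrt\sigma\,\theta)\,d\theta,$$
where $\tilde g$ includes the Jacobian. The change of variables is analytic for $|y|^2<2\min_j m_j$. This gives the continuation along $(0,\omega)$.

For $\sigma$ near $\omega$, poles can occur only in directions near the points $p_\Pi$. There the function $\pm u_i\pm u_j$ has positive derivative in $\sigma$. The integrand is therefore regular when $\operatorname{Im}\sigma$ is small and nonzero. Its two boundary values differ by
$$2\pi i\,\delta\big(\varphi-(\pm u_i\pm u_j)\big)\,g_\Pi .$$
Integrating against $\delta(\sigma-q_m)$ gives the formula. ∎

## 4. Recovering a polygon

Each flag of $P$ specifies a starting vertex and a direction along $\partial P$. Let $N_P(X)$ be the number of flags from which the successive angles and lengths read $X$. It is invariant under reversal of $X$. The *type* of a side is its one-sided arc, up to reversal.

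**Lemma 3.** *Let $P$ satisfy* (A) *or* (B)*, and suppose $N_P=N_Q$ on arcs shorter than $\ell$. Let $X$ have at least two sides, with any two consecutive sides of total length less than $\ell$. Then $N_P(X)=N_Q(X)$.*

*Proof.* *Case 1: $P$ satisfies* (A). Distinct sides of $P$ have distinct types, since otherwise (A) would force them to share both endpoints. The sides of $Q$ shorter than $\ell$ therefore have distinct types as well.

In either polygon, $X$ occurs at most once. It occurs exactly when all its two-sided subarcs occur and the two neighbours of each of its inner sides have different types. This criterion is the same for $P$ and $Q$.

*Case 2: $P$ satisfies* (B). The sequence read from a flag of $P$ depends only on its label. Each one-sided arc $Y$ of $P$ thus has a unique successor $Y'$, and $N_P(YY')=N_P(Y)$. If $|YY'|<\ell$, the same identity holds in $Q$, so every occurrence of $Y$ in $Q$ is followed by $Y'$.

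If all two-sided subarcs of $X$ occur in $P$, both $N_P(X)$ and $N_Q(X)$ therefore equal the count of the first side of $X$. Otherwise both vanish. ∎

*Proof of Theorem 1.* Put $\ell_*=\frac12\min(|\partial P|,|\partial Q|)$ and $c_X=N_P(X)-N_Q(X)$.

**Step 1) Matching the short arcs.** We claim that $c_X=0$ whenever $|X|<\ell_*$. Suppose not, and let $\ell<\ell_*$ be the least length of an arc with $c_X\ne0$.

A closed walk of length $2\ell$ has winding number zero. It therefore sweeps out an arc of length at most $\ell$, with equality only if it runs once along the arc and back. Walks sweeping shorter arcs contribute equally for $P$ and $Q$. So (2.7) gives
$$\sum_{|X|=\ell}c_Xf_X=0 .$$
By Lemma 3, only arcs with one or two sides appear in this relation.

Suppose a two-sided arc appears. Theorem 4 provides arcs $X,X'$ with a common triangle $(l_1,\alpha,l_2)$ and $c_X>0>c_{X'}$. Thus $X$ occurs in $P$, say with middle vertex $v$, and $X'$ occurs in $Q$. The sides of $X'$ are shorter than $\ell$, so their types occur equally often in both polygons. We show that $X'=X$ up to reversal.

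- Under (B), a label determines the type of its side. So the triangle determines the arc.
- Under (A) with $l_1\ne l_2$, the two flags at $v$ have different labels. Each of these labels then occurs on only one side of $P$, and again the triangle determines the arc.
- Under (A) with $l_1=l_2$, the label $(l_1,\alpha)$ occurs only at $v$. Hence $Q$ has exactly two sides carrying this label, with the same types as the sides of $X$. The arc $X'$ consists of these two sides.

This contradicts $c_X>0>c_{X'}$. So only one-sided arcs appear, and Theorem 3 shows that all coefficients vanish. This contradiction proves the claim.

**Step 2) Matching all the sides.** Every side of the polygon with the smaller perimeter is shorter than $\ell_*$. Its multiset of side types is therefore contained in that of the other polygon. For each polygon, the end angles of all the sides sum to $4\pi$, so the two multisets coincide. In particular, $Q$ has $n$ sides and $|\partial Q|=|\partial P|=2\ell_*$.

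**Step 3) Assembling the boundary.**

*Case 1: $n\ge5$.* Call a vertex of $P$ *long* if its two sides have total length at least $\ell_*$. Two long vertices must be adjacent, since otherwise four sides would account for the whole perimeter. So some side contains all the long vertices.

By Lemma 3 with $\ell=\ell_*$, the arc formed by the other $n-1$ sides occurs in $Q$. It passes through all $n$ vertices, so $Q$ is congruent to $P$.

*Case 2: $n=3$.* A triangle is determined by its side lengths.

*Case 3: $n=4$.* The types determine the four angles and the four adjacent pairs of angles. Hence they determine the two opposite pairs, and so the cyclic order of the angles. We may then place $P$ and $Q$ so that their side vectors are $l_jt_j$ and $l'_jt_j$, with the same unit vectors $t_j$. The lengths differ by a permutation of sides with equal pairs of end angles.

If two opposite sides have equal pairs, both polygons are parallelograms or both are isosceles trapezoids. These are determined by their side types.

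Otherwise, after relabelling, the only possible changes are $l_1\leftrightarrow l_2$ and $l_3\leftrightarrow l_4$. A nontrivial change in just one pair violates $\sum(l_j-l_j')t_j=0$. Exchanging both pairs gives the mirror image. ∎

## 5. Counting isopolar polygons

We first recover the perimeter. It is usually read from the singularity of $w_P$ at $t=0$, which is not part of Definition 1.

**Lemma 4.** *If $P\sim Q$, then $|\partial P|=|\partial Q|$.*

*Proof.* We let $\kappa\to0$ in the Laplace transform of (2.5), following Kac's argument for Wiener–Hopf determinants [15]. The term containing $D_k(s_k+s_1)$ stays bounded. In the other term, fix the differences $s_j-s_{j+1}$. The remaining integral is asymptotic to $2\log(1/\kappa)$ and is bounded by $\int e^{-\kappa l_1\cosh s}ds$. Dominated convergence gives
$$\lim_{\kappa\to0}\frac{2\pi}{\log(1/\kappa)}\int e^{-\kappa t}f_\gamma(t)\,dt=\int_{\mathbb R}\prod_j\widehat D_j(p)\,dp .$$
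Multiply by $-e^{-zL}/k(\gamma)$ and sum over $\gamma$. By (2.7), the polygons $P$ and $Q$ have the same function
$$I(z)=\int_{\mathbb R}\log\mathcal D(z,p)\,dp,\qquad\mathcal D(z,p)=\det\big(1-E_z\widehat S(p)\big),\qquad z>0 .$$
Here $E_z$ and $\widehat S(p)$ are the $2n\times2n$ matrices obtained from $E$ and $S$ by replacing $e^{-lA}$, $-\varepsilon R_\alpha$, $T_\alpha$ with $e^{-zl}$, $\widehat R_\alpha(p)$, $\widehat T_\alpha(p)$.

For $z\ge0$ and real $p$, the determinant vanishes only at $(0,0)$. The function $\partial_z\log\mathcal D$ decays exponentially in $p$. The matrix $E_0\widehat S(0)$ is irreducible and doubly stochastic, so its eigenvalue $1$ is simple and has nonzero derivative in $z$. Near the origin, $\mathcal D$ is therefore $z-z_0(p)$ times a nonvanishing analytic function.

To find $z_0$, we use transfer matrices. The amplitudes of the forward and backward waves are transported along a side by $e^{-zlZ}$, where $Z=\operatorname{diag}(1,-1)$. They are transported across a vertex by
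$$\frac1{\widehat T_\alpha}\begin{pmatrix}\widehat T_\alpha^2-\widehat R_\alpha^2&\widehat R_\alpha\\-\widehat R_\alpha&1\end{pmatrix}=e^{\alpha pY},\qquad Y=\frac1{\sinh\pi p}\begin{pmatrix}-\cosh\pi p&1\\-1&\cosh\pi p\end{pmatrix},\qquad Y^2=1 .$$
Thus $\mathcal D=0$ exactly when the ordered product $\mathcal M=\prod_je^{-zl_jZ}e^{\alpha_jpY}$ has trace $2$. Since $Y$ does not depend on the angle and $\sum\alpha_j=2\pi$,
$$\operatorname{Tr}\mathcal M=2\cosh2\pi p+4z\,|\partial P|\cosh^2\pi p+O(z^2).$$
Hence $z_0(p)=-\pi^2p^2/|\partial P|+O(p^4)$. As $z\downarrow0$,
$$I'(z)\sim\int_{\mathbb R}\frac{dp}{z+\pi^2p^2/|\partial P|}=\sqrt{|\partial P|/z}.$$
So $I$ determines the perimeter. ∎

*Proof of Theorem 2.* Suppose that $Q_1,Q_2,\dots$ are pairwise non-congruent and satisfy $Q_m\sim P$. By Proposition 2 and Theorem 3, the first positive singularity of the wave trace lies at twice the shortest side length. Together with Lemma 4, this bounds the number of sides. After passing to a subsequence, all $Q_m$ have the same number of sides, which we label cyclically.

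Choose a maximal set $\mathcal J$ of indices with the following property: along an infinite subsequence, each side indexed by $\mathcal J$ has constant length and constant angles at both ends. Pass to this subsequence. Since the polygons are not congruent, $\mathcal J$ omits some index.

The closed walks confined to $\mathcal J$ contribute the same amount to every $w_{Q_m}$. Subtract this common contribution.

Let $\ell_m$ be the least length of a side of $Q_m$ outside $\mathcal J$. A walk of winding number zero crosses each side an even number of times. Any other closed walk has length at least $|\partial Q_m|>2\ell_m$. Hence the shortest remaining walks are exactly those that run back and forth once on a side of length $\ell_m$ outside $\mathcal J$.

By Theorem 3, their total contribution is singular at $2\ell_m$ and determines the multiset of their types. So $\ell_m$ and this multiset are independent of $m$. There are only finitely many ways to assign these types to the labelled sides. Along a further subsequence, one more side therefore has constant length and constant end angles. This contradicts the maximality of $\mathcal J$. ∎
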